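\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\ini}{in}

\title{Noetherian Quantizations of Poisson Fano Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex Fano manifold with an arbitrary Poisson structure.
We prove that the anticanonical ring of $X$ has a quantization over an algebraic curve whose fibers,
with countably many possible exceptions, are strongly Noetherian, Auslander--Gorenstein, Cohen--Macaulay domains.
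In the same way, every quadratic Poisson bracket on a polynomial ring is quantized by
Noetherian Artin--Schelter regular domains over $\mathbf C$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that every Poisson Fano manifold deforms to Noetherian
non-commutative projective schemes over the field of complex numbers.

Non-commutative projective geometry attaches to a graded algebra $A$ the category $\qgr A$ of
finitely generated graded modules modulo those of finite length (\cite{AZ}).
Its basic theorems assume that $A$ is Noetherian.
The construction of projective Hilbert schemes (\cite{AZ2}) assumes more, namely that $A$ is {\em strongly Noetherian},
i.e., that $A \otimes S$ is Noetherian for every commutative Noetherian algebra $S$ (\cite{ASZ}).
These conditions are hard to read off from generators and relations.
In particular, there is the problem, going back to Artin and Schelter \cite{AS}, of proving that
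regular algebras are Noetherian domains.

There are positive answers for regular algebras of dimension $3$ generated in degree $1$ (\cite{ATV}, \cite{ATV2})
and for Sklyanin algebras (\cite{SS}, \cite{TV}).
The proofs of the Noetherian property divide the algebra by normal elements until a twisted homogeneous
coordinate ring is reached, so they need explicit knowledge of the algebra.
For the quantizations of $\mathbf P^3$, such knowledge is provided by the classification in \cite{Pym}.

On the other hand, Kontsevich (\cite{K1}, \cite{K2}) constructed a formal graded quantization of every
quadratic Poisson bracket and of every Poisson Fano manifold, with no classification available.
The generic fiber of such a quantization is a Noetherian algebra over $\mathbf C((t))$ by Nakayama's lemma.
This does not formally imply the same for a complex value of the parameter,
because the Noetherian property can be lost under field extensions (\cite{RS}).
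Nor does it formally imply the strong Noetherian property (cf.\ \cite{Ro}).

We consider the following situation.
Let $X$ be a complex Fano manifold of dimension $n$, let $\pi$ be a holomorphic Poisson structure on $X$, and let
\[
R = \bigoplus_{m \ge 0} H^0(X, \omega_X^{-m}).
\]
An {\em algebraic quantization} of $(X,\pi)$ is a flat family of graded algebras $A_c$ over a smooth affine
curve $C$, with a point $0 \in C$ such that $A_0 = R$ and such that the first order term of the commutator induces $\pi$
(see Definition \ref{quantization}).
Our main result is as follows.

\begin{Thm}\label{main}
(1) Every Poisson Fano manifold $(X,\pi)$ has an algebraic quantization with the following property.
For every $c \in C$ outside a countable subset, $A_c$ is a strongly Noetherian domain.
It is AS-Gorenstein, Auslander--Gorenstein and Cohen--Macaulay of dimension $n+1$,
and $\qgr A_c$ has homological dimension at most $n$.

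(2) Every quadratic Poisson bracket on $\mathbf C[x_0,\dots,x_n]$ has an algebraic quantization with the same
property, and these fibers $A_c$ are moreover Koszul and AS-regular.
\end{Thm}

The theorem falls short of the problem of Artin and Schelter in two respects.
We do not prove that the exceptional set is finite, and we say nothing about regular algebras which
have no commutative specialization.
For families with integer coefficients, we can restrict the exceptional set further:
it consists of reciprocals of algebraic integers (Corollary \ref{arithmetic}).

The proof is elementary.
A very general complex parameter specializes to $0$ with respect to a valuation of $\mathbf C$, which cannot be discrete.
Reduction along this valuation, followed by a Gr\"obner degeneration, attaches a monomial ideal to each
graded one-sided ideal.
Monomial ideals do not depend on the ground field.
This gives an estimate for Hilbert functions which is uniform over all field extensions,
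and the strong Noetherian property follows from it.
The idea of lifting ring-theoretic properties from a specialization is classical (cf.\ \cite{ATV}),
and the link between the strong Noetherian property and generic flatness is due to \cite{ASZ}.
Initial ideals over valued fields are familiar in commutative algebra (\cite{CM}).

\vskip 1pc

The paper is organized as follows.
In \S 2 we fix the terminology and define commutative specializations.
In \S 3 we construct algebraic quantizations from formal ones.
We prove the strong Noetherian property in \S 4, and the homological properties in \S 5.
We put these together in \S 6.

\section{Graded algebras and their specializations}

A graded algebra $\mathcal A = \bigoplus_{m \ge 0} \mathcal A_m$ over a commutative ring $O$ is
{\em connected} if its part of degree zero is $O$.
The word Noetherian means left and right Noetherian.
We recall that, for a non-negatively graded ring, it is enough to check the ascending chain condition on graded
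one-sided ideals.

Let $A$ be a connected graded Noetherian algebra over a field $L$.
All modules in the next definition are finitely generated and graded, and the conditions are imposed on both sides.
We write $\GK M$ for the degree of growth of $\sum_{i \le m} \dim M_i$, and we put
\[
j(M) = \min \{i \mid \Ext^i_A(M,A) \ne 0\}.
\]

\begin{Defn}
Assume that $A$ has finite graded injective dimension $d$.

(1) $A$ is {\em AS-Gorenstein} if $\Ext^i_A(L,A)$ vanishes for $i \ne d$ and is $1$-dimensional for $i = d$.
It is {\em AS-regular} if in addition its global dimension and $\GK A$ are finite.

(2) $A$ is {\em Auslander--Gorenstein} if $j(N) \ge i$ for all $M$, all $i$, and all non-zero submodules
$N \subset \Ext^i_A(M,A)$.

(3) $A$ is {\em Cohen--Macaulay} of dimension $d$ if $j(M) + \GK M = d$ for all $M \ne 0$.
\end{Defn}

\begin{Defn}\label{specialization}
Let $O$ be a local domain with fraction field $K$ and residue field $\kappa$.
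A {\em commutative specialization} over $O$ is a connected graded $O$-algebra $\mathcal A$ such that:

(1) each $\mathcal A_m$ is a free $O$-module of finite rank;

(2) $R = \mathcal A \otimes_O \kappa$ is a finitely generated commutative algebra.

\noindent
We write $A_S = \mathcal A \otimes_O S$ for a commutative $K$-algebra $S$, and
$R_{\lambda} = R \otimes_{\kappa} \lambda$ for a field $\lambda \supset \kappa$.
\end{Defn}

We do not assume that $O$ is Noetherian, nor that $K$ and $\kappa$ have the same characteristic.

For any field $L \supset K$, there is a valuation ring $V$ of $L$ which dominates $O$, by Chevalley's theorem.
We choose one, denote its residue field by $\lambda$, and put $\mathcal A_V = \mathcal A \otimes_O V \subset A_L$.
We will repeatedly use the fact that a finitely generated torsion free $V$-module is free.

\begin{Lem}\label{subspace}
Let $E$ be a free $V$-module of finite rank, and let $W \subset E \otimes_V L$ be a linear subspace.
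Then $W \cap E$ is a free direct summand of $E$ of rank $\dim W$.
\end{Lem}

\begin{proof}
The quotient $E/(W \cap E)$ is finitely generated and torsion free, hence free.
Moreover $W \cap E$ spans $W$.
\end{proof}

\section{Algebraic quantization}

We will construct the families which appear in Theorem \ref{main}.

\begin{Defn}\label{quantization}
Let $R$ be a finitely generated connected graded commutative $\mathbf C$-algebra with a Poisson bracket of degree $0$.

(1) A {\em formal quantization} of $R$ is a connected graded $\mathbf C[[t]]$-algebra $\hat{\mathcal A}$, whose graded
pieces are free of finite rank, with an isomorphism $\hat{\mathcal A}/t\hat{\mathcal A} \cong R$ under which
$(ab-ba)/t$ induces the given bracket.

(2) An {\em algebraic quantization} of $R$ consists of a smooth connected affine curve $C$, a point $0 \in C$
with a local parameter $t$, and a finitely generated connected graded $\mathcal O(C)$-algebra $\mathcal A$.
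We require that its graded pieces are projective, and that $\mathcal A \otimes_{\mathcal O(C)} \mathbf C[[t]]$ is a
formal quantization of $R$.

A quantization of a Poisson Fano manifold $(X,\pi)$ means a quantization of its anticanonical ring, for a bracket which
induces $\pi$ on the ratios of elements of equal degree.
\end{Defn}

We use the following known result.

\begin{Thm}[\cite{K1}, \cite{K2}]\label{formal}
A polynomial ring with a quadratic Poisson bracket has a formal quantization.
So does every Poisson Fano manifold.
\end{Thm}

We indicate how these statements are obtained from the literature.
The star product of \cite{K1} is equivariant under linear changes of coordinates, so it preserves the grading
when the bracket is quadratic.
For a Fano manifold we have $H^1(X,\mathcal O_X) = H^2(X,\mathcal O_X) = 0$.
Hence $(\mathcal O_X,\pi)$ is quantized by a sheaf of $\mathbf C[[t]]$-algebras (\cite{K2}, \cite{Ye}).
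This sheaf has an invertible dualizing bimodule which deforms $\omega_X$ (\cite{KS}, Chapter 2).
If $\mathcal L$ is its inverse, then one can take
$\hat{\mathcal A} = \bigoplus_{m \ge 0} H^0(X,\mathcal L^{\otimes m})$,
because $H^1(X,\omega_X^{-m}) = 0$ for $m \ge 0$.

\begin{Prop}\label{algebraization}
If $R$ has a formal quantization $\hat{\mathcal A}$, then for every $N \ge 2$ it has an algebraic quantization
which agrees with $\hat{\mathcal A}$ modulo $t^N$.
\end{Prop}

\begin{proof}
We write $R = F/I$, where $F$ is a free associative algebra on finitely many generators of positive degrees.
Since $R$ is commutative and Noetherian, the two-sided ideal $I$ has finitely many homogeneous generators
$r_1,\dots,r_s$, of degrees $d_1,\dots,d_s$.

Lifting the generators of $R$, we obtain a surjection $F \otimes \mathbf C[[t]] \to \hat{\mathcal A}$.
Its kernel is a direct summand in each degree, and it reduces to $I$.
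Therefore the $r_i$ lift to homogeneous elements $\hat r_i$ of the kernel, and these generate it by Nakayama's lemma.

Let $H = \prod_i F_{d_i}$, regarded as an affine space.
A point $(f_1,\dots,f_s)$ of $H$ defines linear maps
\[
\mu_m: \bigoplus_i \bigoplus_{a+b = m - d_i} F_a \otimes F_b \to F_m,
\]
which send $u \otimes v$ in the $i$-th summand to $uf_iv$.
Let $Z \subset H$ be the closed subscheme defined by the minors of size $\dim I_m + 1$ of $\mu_m$, for all $m$.
It is defined by finitely many equations, since $H$ is Noetherian.
The tuple $(\hat r_i)$ is a $\mathbf C[[t]]$-point of $Z$.

By Artin approximation \cite{Ar}, there is a point of $Z$ with values in the henselization of $\mathbf C[t]_{(t)}$
which is congruent to $(\hat r_i)$ modulo $t^N$.
It comes from a morphism $(\tilde r_i): C \to Z$, where $(C,0)$ is a connected affine \'etale neighborhood of
$0 \in \mathbf A^1$.
We put
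\[
\mathcal A' = (F \otimes \mathcal O(C))/(\tilde r_1,\dots,\tilde r_s).
\]
The rank of $\mu_m$ is at most $\dim I_m$ on $C$, with equality at $0$.
Hence $\mathcal A'_m$ is free at $0$ for every $m$.
We define $\mathcal A$ to be the quotient of $\mathcal A'$ by its $\mathcal O(C)$-torsion, which is a two-sided ideal.
Its graded pieces are projective, and it has the same localization at $0$ as $\mathcal A'$.
\end{proof}

\section{Strong Noetherian property}

Let $\mathcal A$ be a commutative specialization over $O$, with the notation of Definition \ref{specialization}.
We will prove the following.

\begin{Thm}\label{strong}
$A_S$ is Noetherian for every commutative Noetherian $K$-algebra $S$.
If $R$ is geometrically integral, then $A_L$ is a domain for every field $L \supset K$.
\end{Thm}

The opposite algebra of $\mathcal A$ is also a commutative specialization, so we consider only left ideals.

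\subsection{Initial ideals}

We fix homogeneous generators of $R$, a set of variables $z_1,\dots,z_g$ of the same positive degrees, and
a monomial order.
We regard a monomial ideal $\mathfrak m$ as a set of monomials, so that it does not involve a ground field.
We denote by $h_{\mathfrak m}(m)$ the number of monomials of degree $m$ which do not belong to $\mathfrak m$.

Let $L \supset K$ be a field, and let $J \subset A_L$ be a graded left ideal.
The image $\bar J$ of $J \cap \mathcal A_V$ in $R_{\lambda}$ is a graded ideal.
We define $\ini(J)$ to be the initial monomial ideal of the inverse image of $\bar J$ in $\lambda[z_1,\dots,z_g]$.

\begin{Lem}\label{initial}
(1) $h_{\ini(J)}(m) = \dim_L (A_L/J)_m$ for all $m$.

(2) $A_L$ is Noetherian.

(3) If $R$ is geometrically integral, then $A_L$ is a domain.
\end{Lem}

\begin{proof}
(1) We have $\dim_{\lambda} \bar J_m = \dim_L J_m$ by Lemma \ref{subspace}.
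The passage to an initial ideal preserves the Hilbert function.

(2) If $J \subset J'$, then $\ini(J) \subset \ini(J')$.
By (1), the second inclusion is strict when the first one is.
There is no infinite strictly ascending chain of monomial ideals.

(3) Let $a$ and $b$ be non-zero homogeneous elements.
After multiplying them by elements of $L^*$, we may assume that they belong to $\mathcal A_V$ and have non-zero
images in $R_{\lambda}$.
Then the image of $ab$ is non-zero.
The case of inhomogeneous elements follows by taking the components of highest degree.
\end{proof}

\subsection{Generic flatness}

The next lemma is known in the theory of multigraded Hilbert schemes (cf.\ \cite{Ma}, \cite{HS}).
We include the short proof.

\begin{Lem}\label{monomial}
For every function $h: \mathbf N \to \mathbf N$, there is an integer $e$ with the following property.
If a monomial ideal $\mathfrak m$ satisfies $h_{\mathfrak m}(m) = h(m)$ for $m \le e$, then
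$h_{\mathfrak m}(m) \le h(m)$ for all $m$.
\end{Lem}

\begin{proof}
Suppose that there is a counterexample $\mathfrak m_e$ for every $e$.
There are only finitely many monomials in each degree.
By a diagonal argument, there is a subsequence of the $\mathfrak m_e$ which is eventually constant in each degree.
Its limit is a monomial ideal $\mathfrak m$ such that $h_{\mathfrak m} = h$.
Since $\mathfrak m$ is finitely generated, it is contained in some $\mathfrak m_e$.
Then $h_{\mathfrak m_e} \le h$, a contradiction.
\end{proof}

\begin{Prop}\label{flat}
Let $S$ be a Noetherian domain over $K$, let $I \subset A_S$ be a graded left ideal, and let $M = A_S/I$.
Then there is a non-zero $f \in S$ such that $M_m[1/f]$ is projective over $S[1/f]$ for all $m$.
\end{Prop}

\begin{proof}
Each $M_m$ is a finitely generated $S$-module.
Let $h(m)$ be its generic rank, and take $e$ as in Lemma \ref{monomial}.
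We choose $f \ne 0$ such that $M_m[1/f]$ is free for $m \le e$.

Let $L$ be the residue field of a prime ideal of $S[1/f]$.
Then $M \otimes_S L = A_L/J$ for a graded left ideal $J$.
By Lemma \ref{initial}, we have $h_{\ini(J)}(m) = h(m)$ for $m \le e$.
Hence
\[
\dim_L (M_m \otimes_S L) = h_{\ini(J)}(m) \le h(m)
\]
for all $m$.
The opposite inequality holds by upper semicontinuity.
A finitely generated module over a Noetherian domain whose fibers have constant dimension is projective.
\end{proof}

We note that the valuation of $L$ is chosen separately for each prime ideal.
No compatibility between these choices is needed, because $e$ depends only on $h$.

\subsection{Base change}

The deduction of the strong Noetherian property from generic flatness follows \cite{ASZ}.

\begin{proof}[Proof of Theorem \ref{strong}]
The second assertion is Lemma \ref{initial} (3).
For the first one, we use Noetherian induction, and assume that $A_{S/\mathfrak a}$ is left Noetherian for all
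non-zero ideals $\mathfrak a \subset S$.

Suppose that $ab = 0$ for non-zero $a,b \in S$.
Then $aA_S$ is a quotient of $A_{S/(b)}$, and $A_S/aA_S = A_{S/(a)}$.
Hence $A_S$ is left Noetherian.
So we may assume that $S$ is a domain, with fraction field $L$.

Let $I \subset A_S$ be a graded left ideal.
By Lemma \ref{initial}, there is a finitely generated graded left ideal $I_0 \subset I$ such that
$I_0 \otimes_S L = I \otimes_S L$.
Let $T$ be the $S$-torsion submodule of $M = A_S/I_0$.
It contains $I/I_0$, so it is sufficient to prove that $T$ is a Noetherian $A_S$-module.

We take $f$ as in Proposition \ref{flat} for $M$.
Then $T$ is the union of the submodules $T^{(i)} = \{x \in M \mid f^ix = 0\}$.
The module $M/fM$ is Noetherian by the induction hypothesis.
Hence the images of the $T^{(i)}$ in it are constant for $i \ge r$, for some $r \ge 1$.
Since $T \cap fM = fT$, we obtain
\[
T = T^{(r)} + fT.
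\]
Thus $f$ acts surjectively on each graded piece of $T/T^{(r)}$.
It also acts nilpotently, because such a piece is a finitely generated $S$-module.
Therefore $T = T^{(r)}$.

It follows that $T \cap f^rM = f^rT = 0$.
So $T$ is a submodule of $M/f^rM$, which is Noetherian by the induction hypothesis.
\end{proof}

\section{Homological properties}

We keep the notation, and we put $A = A_L$ for a field $L \supset K$.
It is Noetherian by Lemma \ref{initial}.

\subsection{Comparison of Ext groups}

Let $M$ be a finitely generated graded left $A$-module.
A {\em lattice} $\mathcal M \subset M$ is the $\mathcal A_V$-submodule generated by a finite set of homogeneous generators of $M$.
Its graded pieces are finitely generated and torsion free over $V$, hence free.
Thus $\bar M = \mathcal M \otimes_V \lambda$ is a finitely generated graded $R_{\lambda}$-module with the same Hilbert function
as $M$.
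In particular, $\GK M$ is equal to the Krull dimension $\dim \bar M$.
For $M = A$, we take $\mathcal M = \mathcal A_V$.
If $\mathcal M$ is a lattice in $M$, then $\mathcal M_{\ge r}$ is a lattice in $M_{\ge r}$, with reduction $\bar M_{\ge r}$.
Indeed, lifts of generators of $\bar M_{\ge r}$ generate $\mathcal M_{\ge r}$ by Nakayama's lemma in each degree.

\begin{Lem}\label{compare}
Let $M$ and $N$ be finitely generated graded left $A$-modules with chosen lattices.

(1) Every resolution of $\bar M$ by graded free $R_{\lambda}$-modules of finite rank lifts to a graded free resolution of
$\mathcal M$.

(2) For all $i$ and $m$, we have
\[
\dim_L \Ext^i_A(M,N)_m \le \dim_{\lambda} \Ext^i_{R_{\lambda}}(\bar M,\bar N)_m.
\]
\end{Lem}

\begin{proof}
(1) A surjection $\bar P \to \bar M$ from a graded free module lifts to a homomorphism $\mathcal P \to \mathcal M$.
The lift is surjective by Nakayama's lemma, applied in each degree.
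It splits over $V$, so its kernel has graded pieces which are free of finite rank, and it reduces to the kernel of
$\bar P \to \bar M$.
We repeat this argument with the kernel in place of $\mathcal M$.

(2) Let $\mathcal P_{\bullet}$ be the resolution in (1).
Then $\Hom_{\mathcal A_V}(\mathcal P_{\bullet}, \mathcal N)_m$ is a complex of free $V$-modules of finite rank.
Its tensor products with $L$ and with $\lambda$ compute the two sides.
The rank of a matrix over $V$ does not increase under reduction.
\end{proof}

\subsection{Auslander and Cohen--Macaulay conditions}

\begin{Prop}\label{Gorenstein}
Assume that $R$ is Gorenstein of Krull dimension $d$.
Then $A$ is AS-Gorenstein, Auslander--Gorenstein and Cohen--Macaulay of dimension $d$.
If $R$ is a polynomial ring, then $A$ is AS-regular, and it is Koszul when the variables have degree $1$.
\end{Prop}

\begin{proof}
The ring $R_{\lambda}$ is also Gorenstein of dimension $d$.
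For a finitely generated graded module $\bar M \ne 0$, the module $\Ext^i_{R_{\lambda}}(\bar M,R_{\lambda})$
vanishes unless $d - \dim \bar M \le i \le d$.
Its Krull dimension is at most $\min(\dim \bar M, d-i)$.
By Lemma \ref{compare}, the graded injective dimension of $A$ is at most $d$, and we have
\begin{equation}\label{bounds}
j(M) \ge d - \GK M, \qquad \GK \Ext^i_A(M,A) \le \min(\GK M, d-i).
\end{equation}
The same holds for right modules.

Let $N \subset \Ext^i_A(M,A)$ be a non-zero submodule.
Then $\GK N \le d-i$, hence $j(N) \ge i$.
This is the Auslander condition.

Let $M \ne 0$ and $\delta = \GK M$, and suppose that $j(M) > d - \delta$.
By (\ref{bounds}), every non-zero module $\Ext^i_A(M,A)$ has GK dimension less than $\delta$.
Applying (\ref{bounds}) again, we see that the same is true for the modules $\Ext^{i'}(\Ext^i(M,A),A)$.
Since $A$ has finite injective dimension on both sides, the biduality spectral sequence gives a finite filtration of $M$
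by subquotients of these modules.
This contradicts $\GK M = \delta$.
Hence $j(M) + \GK M = d$.

We apply this to $M = L$, whose reduction is $\lambda$.
The space $\Ext^i_A(L,A)$ vanishes for $i \ne d$.
For $i = d$ it is non-zero, and its dimension is at most $1$ by Lemma \ref{compare}.
Thus $A$ is AS-Gorenstein of injective dimension $d$.

If $R$ is a polynomial ring, then the Koszul resolution of $\lambda$ lifts to a free resolution of $L$
of the same length and with the same degree shifts.
The global dimension of a connected graded algebra is the projective dimension of its trivial module.
This proves the last assertion.
\end{proof}

\subsection{Homological dimension of $\qgr A$}

\begin{Prop}\label{qgr}
Assume that $R$ is the section ring of an ample line bundle on a smooth, geometrically connected
projective $\kappa$-variety $Y$ of dimension $n$.
Then $\Ext^i_{\qgr A}(M,N) = 0$ for all $i > n$ and all finitely generated graded modules $M$ and $N$.
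\end{Prop}

\begin{proof}
By \cite{AZ}, Proposition 7.2, we have
\[
\Ext^i_{\qgr A}(M,N) = \varinjlim_r \Ext^i_A(M_{\ge r},N)_0,
\]
and there is the same formula for $R_{\lambda}$.

We claim that the direct system for $R_{\lambda}$ is eventually constant.
The quotient $\bar M_{\ge r}/\bar M_{\ge r+1}$ is a direct sum of copies of $\lambda$ placed in degree $r$.
Each $\Ext^{i}_{R_{\lambda}}(\lambda,\bar N)$ is finite dimensional, so its part of degree $r$ vanishes for large $r$.
The claim follows from the long exact sequence.

The category $\qgr R_{\lambda}$ is the category of coherent sheaves on $Y_{\lambda}$, which has homological dimension $n$.
Hence, for a given $i > n$, we have $\Ext^i_{R_{\lambda}}(\bar M_{\ge r},\bar N)_0 = 0$ for large $r$.
Then $\Ext^i_A(M_{\ge r},N)_0 = 0$ for large $r$ by Lemma \ref{compare}.
\end{proof}

\section{Complex parameters}

It remains to realize the fibers of an algebraic quantization as base changes of a commutative specialization.

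\begin{proof}[Proof of Theorem \ref{main}]
Let $R$ be the anticanonical ring of $X$ in case (1), and the polynomial ring in case (2).
It is a finitely generated domain of dimension $n+1$, and it is the section ring of an ample line bundle on a
smooth projective variety of dimension $n$.
It is Gorenstein.
Indeed, in case (1), we have $H^i(X,\omega_X^{-m}) = 0$ for $0 < i < n$ and all $m \in \mathbf Z$ by Kodaira vanishing
and Serre duality.
So $R$ is Cohen--Macaulay, and its canonical module is $R(-1)$.

By Theorem \ref{formal} and Proposition \ref{algebraization}, we obtain an algebraic quantization $\mathcal A$ over a
pointed curve $(C,0)$.
It is the quotient by the torsion of an algebra with finitely many generators and relations.
Hence there is a countable algebraically closed field $k \subset \mathbf C$ over which $C$, the point $0$,
these relations, the variety and the chosen presentation of $R$ are all defined.
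Taking the quotient by the torsion commutes with the extension from $k$ to $\mathbf C$.
Thus $\mathcal A$ comes from an algebra $\mathcal A_k$ on a smooth affine $k$-curve $C_k$, with projective graded pieces.

Let $O$ be the local ring of $C_k$ at $0$.
Then $\mathcal A_k \otimes O$ is a commutative specialization over $O$, whose special fiber is the $k$-form of $R$.

Let $c \in C(\mathbf C)$ be a point which does not belong to the countable set $C_k(k)$.
It lies over the generic point of $C_k$.
So the evaluation at $c$ defines an embedding of the fraction field $K$ of $O$ into $\mathbf C$, and we have
\[
A_c = (\mathcal A_k \otimes O) \otimes_O \mathbf C.
\]
Every commutative Noetherian $\mathbf C$-algebra is a $K$-algebra through this embedding.
By Theorem \ref{strong}, $A_c$ is a strongly Noetherian domain.
The other assertions are Propositions \ref{Gorenstein} and \ref{qgr} for $L = \mathbf C$.
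\end{proof}

The argument applies to any flat family of graded algebras with a commutative fiber, whether or not it is obtained
from Theorem \ref{formal}.
It also applies to algebraic values of the parameter, if we use $p$-adic valuations.

\begin{Cor}\label{arithmetic}
Let
\[
\mathcal B = \mathbf Z[t]\langle x_0,\dots,x_n \rangle/(x_ix_j - x_jx_i - t\,q_{ij} \mid i < j),
\]
where the $q_{ij}$ are homogeneous of degree $2$ in the $x_l$, with coefficients in $\mathbf Z[t]$.
Assume that $\mathcal B \otimes_{\mathbf Z[t]} \mathbf Q(t)$ has Hilbert series $(1-s)^{-n-1}$.
Let $c \in \mathbf C^*$ be such that $1/c$ is not an algebraic integer.
Then the complex algebra $B_c$ obtained by putting $t = c$ is a strongly Noetherian, Koszul, AS-regular domain,
and it is Auslander--Gorenstein and Cohen--Macaulay.
\end{Cor}

\begin{proof}
Since $1/c$ is not integral over $\mathbf Z$, the element $c$ is not a unit of $\mathbf Z[c]$.
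Let $O \subset \mathbf C$ be the localization of $\mathbf Z[c]$ at a maximal ideal containing $c$,
and let $\mathcal A = \mathcal B \otimes_{\mathbf Z[t]} O$.
Its special fiber is the polynomial ring in $n+1$ variables over the residue field.
By Nakayama's lemma, $\mathcal A_m$ is generated by $\binom{m+n}{n}$ elements.
On the other hand, its generic rank is at least $\binom{m+n}{n}$, by upper semicontinuity on
$\operatorname{Spec} \mathbf Z[t]$.
Hence $\mathcal A_m$ is free, and $\mathcal A$ is a commutative specialization over $O$.
We conclude by Theorem \ref{strong} and Proposition \ref{Gorenstein}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar}
M. Artin, {\em Algebraic approximation of structures over complete local rings},
Publ. Math. IH\'ES {\bf 36} (1969), 23--58.

\bibitem{AS}
M. Artin and W. Schelter, {\em Graded algebras of global dimension $3$},
Adv. Math. {\bf 66} (1987), 171--216.

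\bibitem{ASZ}
M. Artin, L. W. Small and J. J. Zhang, {\em Generic flatness for strongly Noetherian algebras},
J. Algebra {\bf 221} (1999), 579--610.

\bibitem{ATV}
M. Artin, J. Tate and M. Van den Bergh, {\em Some algebras associated to automorphisms of elliptic curves},
The Grothendieck Festschrift I, Birkh\"auser, 1990, 33--85.

\bibitem{ATV2}
M. Artin, J. Tate and M. Van den Bergh, {\em Modules over regular algebras of dimension $3$},
Invent. Math. {\bf 106} (1991), 335--388.

\bibitem{AZ}
M. Artin and J. J. Zhang, {\em Noncommutative projective schemes},
Adv. Math. {\bf 109} (1994), 228--287.

\bibitem{AZ2}
M. Artin and J. J. Zhang, {\em Abstract Hilbert schemes},
Algebr. Represent. Theory {\bf 4} (2001), 305--394.

\bibitem{CM}
A. J. Chan and D. Maclagan, {\em Gr\"obner bases over fields with valuations},
Math. Comp. {\bf 88} (2019), 467--483.

\bibitem{HS}
M. Haiman and B. Sturmfels, {\em Multigraded Hilbert schemes},
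J. Algebraic Geom. {\bf 13} (2004), 725--769.

\bibitem{KS}
M. Kashiwara and P. Schapira, {\em Deformation quantization modules},
Ast\'erisque {\bf 345} (2012).

\bibitem{K1}
M. Kontsevich, {\em Deformation quantization of Poisson manifolds},
Lett. Math. Phys. {\bf 66} (2003), 157--216.

\bibitem{K2}
M. Kontsevich, {\em Deformation quantization of algebraic varieties},
Lett. Math. Phys. {\bf 56} (2001), 271--294.

\bibitem{Ma}
D. Maclagan, {\em Antichains of monomial ideals are finite},
Proc. Amer. Math. Soc. {\bf 129} (2001), 1609--1615.

\bibitem{Pym}
B. Pym, {\em Quantum deformations of projective three-space},
Adv. Math. {\bf 281} (2015), 1216--1241.

\bibitem{RS}
R. Resco and L. W. Small, {\em Affine Noetherian algebras and extensions of the base field},
Bull. London Math. Soc. {\bf 25} (1993), 549--552.

\bibitem{Ro}
D. Rogalski, {\em Generic noncommutative surfaces},
Adv. Math. {\bf 184} (2004), 289--341.

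\bibitem{SS}
S. P. Smith and J. T. Stafford, {\em Regularity of the four dimensional Sklyanin algebra},
Compositio Math. {\bf 83} (1992), 259--289.

\bibitem{TV}
J. Tate and M. Van den Bergh, {\em Homological properties of Sklyanin algebras},
Invent. Math. {\bf 124} (1996), 619--647.

\bibitem{Ye}
A. Yekutieli, {\em Twisted deformation quantization of algebraic varieties},
Adv. Math. {\bf 268} (2015), 241--305.

\end{thebibliography}

\end{document}
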